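\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem*{claim}{Claim}

\newcommand{\z}{{\mathbb Z}}
\newcommand{\q}{{\mathbb Q}}
\newcommand{\rr}{{\mathbb R}}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}

\title[A polynomial local-global principle]{A polynomial local-global principle for representations of quadratic forms in arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A theorem of Hsia, Kitaoka and Kneser says that a positive definite integral lattice $M$ of rank at least $2n+3$ represents every locally represented lattice of rank $n$ whose minimum is large enough. We show that if the rank of $M$ is at least $Cn$, then a minimum of $(2n\mu)^CH$ is large enough. Here $C$ is an absolute constant, $\mu$ is the $Cn$-th successive minimum of $M$, and $M$ is generated by vectors of norm at most $H$. The bound involves neither the rank nor the determinant of $M$, and its dependence on $H$ is optimal.
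\end{abstract}

\maketitle

\section{Introduction}

To decide whether one positive definite quadratic form represents another is among the oldest problems in the arithmetic of forms. A representation over $\z$ gives one over $\z_p$ for every prime $p$, but the converse fails, even for sums of squares. Mordell \cite{M1} wrote every positive definite binary form as a sum of five squares of integral linear forms, and later found \cite{M2} that $E_6$ is not a sum of any number of such squares.

The converse is restored when the form to be represented takes no small values. For integers represented by forms in at least five variables, this is Tartakowsky's theorem. The general statement is the following. Throughout the paper, all lattices are positive definite.

\begin{thm}[Hsia--Kitaoka--Kneser \cite{HKK}]\label{thm:HKK}
Let $M$ be an integral lattice of rank $N\ge 2n+3$. The lattices of rank $n$ that are represented by $M$ locally but not globally have bounded minimum.
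\end{thm}

Let $c(M,n)$ denote the largest of these minima, or $0$ if there is no such lattice. Any application of Theorem \ref{thm:HKK} in which $M$ or $n$ varies depends on the size of this constant.

For $n=1$, Watson \cite{W} bounded it by a power of $\det M$; see also \cite{BD,HI}, and \cite{KMVY} for number fields. For $n>1$, Dietmann and Harvey \cite{DH} applied the circle method to a fixed $M$, whose rank must be large in terms of $n$ and of the ratios of the successive minima of the represented lattice. Ergodic methods reach small codimension under additional local hypotheses \cite{EV}, and they have been made effective in each fixed rank \cite{ELMW}. Growth in $n$ has been studied for the sum of squares $I_N$. The method of Beli, Chan, Icaza and Liu \cite{BCIL} gives $c(I_N,n)\le e^{O(\sqrt n)}$ once $N$ exceeds a constant times $n^2$; see \cite{CI}.

These results leave open whether $c(M,n)$ is bounded by a fixed power of $n$ and of the coefficients of $M$. A bound in terms of $\det M$ cannot give this, even for $n=1$, because the determinant of a form with bounded coefficients may be exponential in $N$.

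We prove such a bound whenever $N$ is at least a constant multiple of $n$. Write $\mu_i(M)$ for the $i$-th successive minimum of the quadratic form on $M$. Let $H(M)$ be the least integer such that $M$ is generated by its vectors of norm at most $H(M)$.

\begin{thm}\label{mainthm}
There is an absolute constant $C\in\mathbb N$ with the following property. Let $n\ge1$, and let $M$ be an integral lattice of rank at least $Cn$. Then $M$ represents every locally represented lattice $L$ of rank $n$ with
\[
\min L\ge \bigl(2n\,\mu_{Cn}(M)\bigr)^C H(M).
\]
\end{thm}

\begin{cor}\label{cor:main}
There is an absolute constant $C'$ such that the following hold for every integral lattice $M$ of rank $N\ge C'n$.
\begin{enumerate}
\item If $M$ has a Gram matrix with entries at most $h$, then $c(M,n)\le(2nh)^{C'}$.
\item If $\ell$ is a positive integer with $\ell M^\#\subseteq M$, then $c(M,n)\le (N\ell)^{C'}$.
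\end{enumerate}
\end{cor}

The first bound is uniform in $N$, and the second is uniform over a genus. We show in Theorem \ref{thm:lower} that the exponent $1$ of $H(M)$ in Theorem \ref{mainthm} cannot be lowered, and that positive powers of both $n$ and $\mu_{Cn}(M)$ must occur.

\begin{rmk}
The constant $C$ that we obtain is large, and we have not tried to reduce it. Our method says nothing in the range $2n+3\le N<Cn$.
\end{rmk}

We now outline the argument. As in \cite{HKK}, the representation is a sum of two orthogonal pieces. A small piece takes care of the local conditions, and a large piece supplies the rest. The work lies in keeping both pieces under polynomial control.

The large piece comes from Theorem \ref{thm:squares}, which says that a lattice of rank $n$ and minimum at least $10^8n^{10}$ is represented by $I_{11n}$. We embed the vectors of a suitable basis one at a time. Each of them receives a few new coordinates of the form $1,b,b^2,\ldots$, in which later vectors can correct their inner products with it. To move this representation into $M$, we find $11n$ orthogonal vectors of a common norm $c$ among the short vectors of $M$. The integer $c$ is polynomial in $n$ and $\mu_{Cn}(M)$.

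The small piece then only needs to have the correct Gram matrix modulo $c$. An argument of Chevalley--Warning type shows that it can be built from at most $2n^2c$ generators of $M$. This is why the rank of $M$ does not appear in the bound.

Section \ref{sec:prelim} fixes notation and collects the tools. Section \ref{sec:squares} treats sums of squares. Theorem \ref{mainthm} and Corollary \ref{cor:main} are proved in Section \ref{sec:general}, and Section \ref{sec:lower} contains the lower bounds.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and terminology}
A lattice $L$ is a discrete subgroup of a Euclidean space with inner product $B$. We call $Q(x)=B(x,x)$ the \emph{norm} of $x$, and $|x|=Q(x)^{1/2}$ its \emph{length}. The lattice is \emph{integral} if $B(L,L)\subseteq\z$. Its \emph{dual} is
\[
L^\#=\{x\in\rr L: B(x,L)\subseteq\z\},
\]
and $\det L$ is the determinant of a Gram matrix. The number $\mu_i(L)$ is the least $\mu$ such that $L$ has $i$ linearly independent vectors of norm at most $\mu$, and $\min L=\mu_1(L)$. Thus $\mu_i(L)\le H(L)$ for all $i$.

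We write $I_N$ for $\z^N$ with the standard inner product, $L(s)$ for $L$ with the form $sB$, and $L_p=L\otimes\z_p$. A \emph{representation} of $L$ by $M$ is a linear map $L\to M$ preserving $B$. We say that $L$ is \emph{locally represented} by $M$ if $L_p$ is represented by $M_p$ for every prime $p$. Our reference for $\z_p$-lattices is \cite{OM}.

\subsection{Lattices and their duals}
We use the following facts about a lattice $L$ of rank $d$.
\begin{enumerate}
\item[(G1)] $\mu_1(L)\cdots\mu_d(L)\le d^d\det L$. This follows from Minkowski's second theorem.
\item[(G2)] $L$ has a basis of vectors of norm at most $d^2\mu_d(L)$ \cite[Chapter V, Lemma 8]{Ca}.
\item[(G3)] $\mu_1(L^\#)\mu_d(L)\le d^2$ \cite[Theorem 2.1]{Ba}.
\item[(G4)] If $L'$ is a primitive sublattice of $L$ and $\Phi=\{\varphi\in L^\#:B(\varphi,L')=0\}$, then $\det L'=\det L\cdot\det\Phi$.
\end{enumerate}

The basis in the next lemma is a reciprocal Korkine--Zolotarev basis, in the sense of Lagarias, Lenstra and Schnorr \cite{LLS}.

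\begin{lem}\label{lem:basis}
A lattice $L$ of rank $n$ has a basis $v_1,\ldots,v_n$ whose Gram--Schmidt lengths $g_1,\ldots,g_n$ satisfy
\[
g_i\ge\frac{\sqrt{\min L}}{n}\qquad\text{and}\qquad g_jg_{j+1}\cdots g_i\le(ng_i)^{i-j+1}\qquad(1\le j\le i\le n).
\]
\end{lem}

\begin{proof}
Put $L^{(n)}=L$. Given $L^{(i)}$ of rank $i$, take a shortest non-zero vector $\varphi_i$ of its dual. As $\varphi_i$ is primitive, there is $v_i\in L^{(i)}$ with $B(v_i,\varphi_i)=1$. Let $L^{(i-1)}=L^{(i)}\cap\varphi_i^\perp$. Then $v_1,\ldots,v_i$ is a basis of $L^{(i)}$, and $g_i=1/|\varphi_i|$.

By (G3), $L^{(i)}$ has $i$ independent vectors of length at most $ng_i$. This gives the first inequality. The projection of $L^{(i)}$ orthogonally to $L^{(j-1)}$ has covolume $g_j\cdots g_i$, and it contains $i-j+1$ independent vectors of length at most $ng_i$. The second inequality follows from Hadamard's inequality.
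\end{proof}

\subsection{Some lemmas}
We need Tartakowsky's theorem only in bounded rank, and only in the following weak quantitative form. It is contained in Watson's work \cite{W}; see also the introduction of \cite{BD}.

\begin{lem}[Watson]\label{lem:Watson}
There is an absolute constant $a\in\mathbb N$ such that an integral lattice $J$ of rank between $5$ and $10$ represents every locally represented integer that is at least $(2\det J)^a$.
\end{lem}

The letter $a$ denotes this constant for the rest of the paper. The local hypothesis will be checked with the next lemma.

\begin{lem}\label{lem:local}
A non-degenerate integral $\z_p$-lattice $J$ of rank $4$ or $5$ represents every element of $32(\det J)\z_p$.
\end{lem}

\begin{proof}
Let $J'\supseteq J$ be maximal among the lattices on $\q_pJ$ with $Q(J')\subseteq\z_p$, and put $t=[J':J]$. Since $2B(J',J')\subseteq\z_p$, we have $32\det J'\in\z_p$. Hence $t^2$ divides $32\det J$.

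The space $\q_pJ$ represents every element of $\q_p$ \cite[63:18]{OM}. Every vector with norm in $\z_p$ lies in a maximal lattice, and all maximal lattices on the space are isometric \cite[91:2]{OM}. So $Q(J')=\z_p$, and the lemma follows from $tJ'\subseteq J$.
\end{proof}

The last lemma says that a representation modulo $c$ needs few generators. Its proof is the usual argument for the Chevalley--Warning theorem with variables in $\{0,1\}$ and a prime power modulus; compare \cite{AFK,BS}.

\begin{lem}\label{lem:few}
Let $L$ be a lattice with basis $v_1,\ldots,v_n$ that is locally represented by an integral lattice $M$, and let $c\in\mathbb N$. There are $x_1,\ldots,x_n\in M$ with
\[
B(x_i,x_j)\equiv B(v_i,v_j)\pmod c\qquad\text{and}\qquad |x_i|\le 2n^2c^2\sqrt{H(M)}
\]
for all $i,j$.
\end{lem}

\begin{proof}
Let $\mathcal S$ be the set of vectors of $M$ of norm at most $H(M)$. It generates $M$.

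Fix a prime power $q=p^k$. By hypothesis, the congruences can be solved modulo $q$. Choose a solution $x_i=\sum_{t=1}^su_{it}m_t$, with $u_{it}\in\z$ and $m_t\in\mathcal S$, for which $s$ is minimal. For $i\le j$, consider the integral polynomial
\[
F_{ij}(z)=B\Bigl(\sum_tz_tu_{it}m_t,\ \sum_tz_tu_{jt}m_t\Bigr)-B(v_i,v_j)
\]
in $z=(z_1,\ldots,z_s)$, which has degree at most $2$. Put
\[
P(z)=\prod_{i\le j}\ \prod_{l=0}^{k-1}\Biggl(1-\binom{F_{ij}(z)}{p^l}^{p-1}\Biggr).
\]
Then $\deg P\le n(n+1)(q-1)$. For an integer $F$, the number $\binom F{p^l}$ is congruent modulo $p$ to the $l$-th $p$-adic digit of $F$. So for $z\in\{0,1\}^s$, we have $P(z)\equiv1\pmod p$ if $q$ divides every $F_{ij}(z)$, and $P(z)\equiv 0\pmod p$ otherwise.

By the minimality of $s$, the first case occurs only for $z=(1,\ldots,1)$. Hence
\[
\sum_{z\in\{0,1\}^s}(-1)^{z_1+\cdots+z_s}P(z)\ne0.
\]
Some monomial of $P$ must therefore involve all the variables, and $s\le n(n+1)(q-1)\le 2n^2q$.

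Apply this to each prime power exactly dividing $c$. The sum of these prime powers is at most $c$. The Chinese remainder theorem gives a solution modulo $c$ in the span of at most $2n^2c$ elements of $\mathcal S$. Reducing its coefficients to the interval $[0,c)$ gives the bound on $|x_i|$.
\end{proof}

\section{When $M=I_N$: the sum of squares case}\label{sec:squares}

In this section we prove the following theorem, to which the general case will be reduced.

\begin{thm}\label{thm:squares}
Every integral lattice $L$ of rank $n$ with $\min L\ge10^8n^{10}$ is represented by $I_{11n}$.
\end{thm}

\subsection{Rounding inside a hyperplane}
Let $b\ge2$ be an integer. We call $w\in\z^k$ \emph{$b$-flexible} if for every $u\in\rr^k$ with $B(u,w)\in\z$ there is $z\in\z^k$ such that
\[
B(z,w)=B(u,w)\qquad\text{and}\qquad|z-u|\le3b\sqrt k.
\]
We construct such vectors from the powers of $b$, as is done for the gadget vectors of lattice cryptography \cite{MP}.

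\begin{lem}\label{lem:flexible}
For all integers $b,W\ge2$, there is a $b$-flexible vector $w\in\z^k$ with $Q(w)=W$ and $k\le5+\log\sqrt W/\log b$.
\end{lem}

\begin{proof}
Let $h\ge0$ be the largest integer with $2b^{2h}\le W$. Then $1+b^2+\cdots+b^{2h}\le W$. By the four square theorem there is a vector
\[
w=(1,b,\ldots,b^h,w_1,w_2,w_3,w_4)\in\z^{h+5}
\]
of norm $W$. The bound on $k=h+5$ holds because $b^h\le\sqrt W$.

Suppose that $B(u,w)\in\z$, and round each coordinate of $u$ to a nearest integer to obtain $z'$. The integer $E=B(u-z',w)$ satisfies
\[
|E|\le\tfrac12\bigl(2b^h+2\sqrt W\bigr)\le b^h+\sqrt2\,b^{h+1}\le2b^{h+1}.
\]
Expanding $|E|$ in base $b$, we can write $E=\sum_{l=0}^h\epsilon_lb^l$ with integers $|\epsilon_l|\le2b$. Put $z=z'+(\epsilon_0,\ldots,\epsilon_h,0,0,0,0)$. Then $B(z,w)=B(u,w)$, and every coordinate of $z-u$ has absolute value at most $3b$.
\end{proof}

\subsection{Embedding one vector at a time}

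\begin{proof}[Proof of Theorem \ref{thm:squares}]
Take the basis $v_1,\ldots,v_n$ of Lemma \ref{lem:basis}, so that $g_i\ge10^4n^4$ for all $i$. Write $v_i=v_i^*+\sum_{j<i}\theta_{ij}v_j^*$, where $v_i^*$ are the Gram--Schmidt vectors. Put
\[
\gamma_j=\min_{i\ge j}g_i,\qquad b_j=\lfloor\sqrt{\gamma_j}\rfloor\ge\gamma_j^{1/3},\qquad\kappa_j=5+\frac{3\log g_j}{\log\gamma_j}.
\]
Split $\{1,\ldots,n\}$ into the maximal intervals on which $\gamma_j$ is constant. On such an interval, with right endpoint $i$, the constant value is $g_i$. By Lemma \ref{lem:basis}, the average of $\log g_j$ over the interval is at most $\log(ng_i)\le2\log g_i$. Therefore
\begin{equation}\label{eqn:kappa}
\kappa_1+\cdots+\kappa_n\le11n.
\end{equation}

We construct, for $i=1,\ldots,n$, an integer $k_i\le\kappa_i$ and a vector $x_i\in\z^{k_1}\perp\cdots\perp\z^{k_i}$ with the following properties.
\begin{enumerate}
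\item[(i)] $B(x_i,x_j)=B(v_i,v_j)$ for $j\le i$.
\item[(ii)] The component $w_i$ of $x_i$ in $\z^{k_i}$ is $b_i$-flexible.
\item[(iii)] The Gram--Schmidt vector of $x_i$ is $x_i^*=d_i+w_i$, where $d_i$ is supported on the first $i-1$ blocks and $|d_i|\le|w_i|/n$.
\end{enumerate}
By (i) and \eqref{eqn:kappa}, this will prove the theorem.

Suppose that $x_1,\ldots,x_{i-1}$ have been constructed. Put $t=\sum_{j<i}\theta_{ij}x_j^*$, and write $t=(t_1,\ldots,t_{i-1})$ with $t_j\in\rr^{k_j}$. By (i),
\begin{equation}\label{eqn:t}
B(t,x_j)=B(v_i,v_j)\quad(j<i),\qquad Q(t)=Q(v_i)-g_i^2.
\end{equation}

\begin{claim}
There is an integral vector $z=(z_1,\ldots,z_{i-1})$ such that $z-t$ is orthogonal to $x_1,\ldots,x_{i-1}$ and $|z-t|\le g_i/(3n)$.
\end{claim}

We choose the blocks of $z$ in order. Assume that $z_1,\ldots,z_{j-1}$ have been chosen so that
\[
e_{j-1}=(z_1-t_1,\ldots,z_{j-1}-t_{j-1})
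\]
is orthogonal to $x_1,\ldots,x_{j-1}$; we start with $e_0=0$. Put
\[
u=t_j-\frac{B(e_{j-1},d_j)}{Q(w_j)}\,w_j\in\rr^{k_j}.
\]
The vector $(e_{j-1},u-t_j)$ is orthogonal to $x_1,\ldots,x_{j-1}$ and to $x_j^*$, hence also to $x_j$. Since $x_j$ is supported on the first $j$ blocks, \eqref{eqn:t} gives
\[
B\bigl((z_1,\ldots,z_{j-1},u),x_j\bigr)=B(t,x_j)=B(v_i,v_j)\in\z.
\]
It follows that $B(u,w_j)\in\z$. By (ii), there is $z_j\in\z^{k_j}$ with $B(z_j,w_j)=B(u,w_j)$ and $|z_j-u|\le3b_j\sqrt{k_j}$. Then $e_j=(e_{j-1},z_j-t_j)$ is orthogonal to $x_1,\ldots,x_j$.

By (iii) we have $|u-t_j|\le|e_{j-1}|/n$, and $b_j\le\sqrt{g_i}$ because $j<i$. Hence
\[
|e_j|\le\Bigl(1+\frac1n\Bigr)|e_{j-1}|+3\sqrt{g_i\kappa_j}.
\]
Now $(1+1/n)^n<3$, and $\sum_j\sqrt{\kappa_j}\le\sqrt{11}\,n$ by \eqref{eqn:kappa}. Since $\sqrt{g_i}\ge100n^2$, we obtain
\[
|z-t|=|e_{i-1}|\le30n\sqrt{g_i}\le\frac{g_i}{3n},
\]
which proves the claim.

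Put $d_i=z-t$. This vector is orthogonal to $t$, so by \eqref{eqn:t} the integer $W=Q(v_i)-Q(z)$ satisfies
\[
W=g_i^2-Q(d_i),\qquad\text{and thus}\qquad\tfrac89g_i^2\le W\le g_i^2.
\]
Lemma \ref{lem:flexible} gives a $b_i$-flexible vector $w_i\in\z^{k_i}$ of norm $W$, with $k_i\le\kappa_i$. Let $x_i=z+w_i$. Properties (i) and (ii) hold by construction. Moreover, $x_i^*=x_i-t=d_i+w_i$ and $|d_i|\le g_i/(3n)\le|w_i|/n$, which is (iii).
\end{proof}

\section{When $M$ is arbitrary: the general case}\label{sec:general}

Throughout this section we put
\[
C_0=10^5a\qquad\text{and}\qquad r=C_0n.
\]
The following lemma provides a scaled copy of $I_{11n}$ orthogonal to $n$ given vectors. It is important that the scale $c$ is chosen before these vectors, and that they may be longer than $c$.

\begin{lem}\label{lem:frame}
Let $K$ be an integral lattice of rank $r$ with a basis of vectors of norm at most $\mu$, where $\mu\in\mathbb N$. There is a positive integer $c\le(r\mu)^{4100a}$ with the following property. For any $\varphi_1,\ldots,\varphi_n\in K^\#$ of length at most $cr\sqrt\mu$, there are $11n$ pairwise orthogonal vectors of norm $c$ in $K$ that are orthogonal to every $\varphi_i$.
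\end{lem}

We first deduce the main results from this lemma.

\begin{proof}[Proof of Theorem \ref{mainthm}]
Assume that $M$ has rank at least $r$, and write $\mu=\mu_r(M)$ and $H=H(M)$. Let $K\subseteq M$ be generated by $r$ independent vectors of norm at most $\mu$, and let $c$ be given by Lemma \ref{lem:frame}. We show that $M$ represents every locally represented lattice $L$ of rank $n$ whose minimum $m$ satisfies
\begin{equation}\label{eqn:m}
m\ge16C_0^2n^{10}c^4H.
\end{equation}
Since $c\le(C_0n\mu)^{4100a}$ and $2n\mu\ge2$, this implies the theorem for any sufficiently large absolute constant $C\ge C_0$.

By (G2) and (G3), the lattice $L^\#$ has a basis $f_1,\ldots,f_n$ with $|f_i|\le n^2/\sqrt m$. Let $v_1,\ldots,v_n$ be the dual basis of $L$. Take $x_1,\ldots,x_n\in M$ as in Lemma \ref{lem:few}, and let $\varphi_i$ be the orthogonal projection of $x_i$ to $\rr K$. Then $\varphi_i\in K^\#$, because $M$ is integral.

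Adding an element of $cK$ to $x_i$ changes neither the congruences modulo $c$ nor the vector $x_i-\varphi_i$. So we may arrange that $|\varphi_i|\le cr\sqrt\mu$. As $\mu\le H$, we then have
\[
|x_i|\le2n^2c^2\sqrt H+cr\sqrt\mu\le2C_0n^2c^2\sqrt H.
\]
By Lemma \ref{lem:frame}, there are pairwise orthogonal vectors $y_1,\ldots,y_{11n}\in K$ of norm $c$ that are orthogonal to all the $\varphi_i$, and hence to all the $x_i$.

Define $\sigma_0:L\to M$ by $\sigma_0(v)=\sum_iB(v,f_i)x_i$, so that $\sigma_0(v_i)=x_i$. By \eqref{eqn:m},
\[
|\sigma_0(v)|\le n\cdot\frac{n^2}{\sqrt m}\cdot2C_0n^2c^2\sqrt H\,|v|\le\frac{|v|}2\qquad(v\in L).
\]
Consider the bilinear form
\[
B'(v,v')=\frac{B(v,v')-B(\sigma_0(v),\sigma_0(v'))}{c}
\]
on $L$. It is integral by the choice of the $x_i$. It satisfies $B'(v,v)\ge3Q(v)/(4c)$, so it is positive definite, and its minimum is at least $3m/(4c)\ge10^8n^{10}$.

By Theorem \ref{thm:squares}, there are linear forms $\tau_1,\ldots,\tau_{11n}:L\to\z$ with $B'(v,v')=\sum_j\tau_j(v)\tau_j(v')$. Put
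\[
\sigma(v)=\sigma_0(v)+\sum_{j=1}^{11n}\tau_j(v)y_j\in M.
\]
Then $B(\sigma(v),\sigma(v'))=B(\sigma_0(v),\sigma_0(v'))+cB'(v,v')=B(v,v')$. Thus $\sigma$ is a representation of $L$ by $M$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
In the first case, $\mu_{Cn}(M)\le H(M)\le h$. In the second case, $Q(M^\#)\subseteq\ell^{-1}\z$, so $\mu_1(M^\#)\ge1/\ell$. Then (G3) and (G2) give $\mu_N(M)\le N^2\ell$ and $H(M)\le N^4\ell$. Both assertions now follow from Theorem \ref{mainthm}.
\end{proof}

It remains to prove Lemma \ref{lem:frame}. We choose the vectors one after another. Each is found by Lemma \ref{lem:Watson}, inside a sublattice of rank at most $10$ that is orthogonal to everything chosen before.

\begin{proof}[Proof of Lemma \ref{lem:frame}]
For each prime $p$, put $\alpha_p=\lfloor4\ord_p(\det K)/r\rfloor$, and let $\delta=\prod_pp^{\alpha_p}$. Since $\det K\le\mu^r$, we have $\delta\le\mu^4$. Define
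\[
c=32\delta^5(r\mu)^{4000a},\qquad A=cr\sqrt\mu,\qquad\nu=(r\mu)^{10}A^{192n/r}.
\]
Then $c\le(r\mu)^{4100a}$. A vector of norm $c$ in $K$ lies in $K^\#$ and has length at most $A$. It therefore suffices to prove the following.

\begin{claim}
Given at most $12n$ vectors of $K^\#$ of length at most $A$, there is a vector of norm $c$ in $K$ that is orthogonal to all of them.
\end{claim}

Let $K'$ be the set of vectors of $K$ orthogonal to the given ones. It is a primitive sublattice of rank $d\ge r-12n\ge7r/8$. By (G4) and Hadamard's inequality, $\det K'\le\mu^rA^{24n}$. Put $s=d-r/8$, which is an integer with $s\ge3r/4$. All successive minima of $K'$ are at least $1$, so (G1) gives
\[
\mu_s(K')^{r/8}\le r^r\mu^rA^{24n}.
\]
Let $K''$ be the intersection of $K'$ with the span of $s$ independent vectors of $K'$ of norm at most $\mu_s(K')$. This is a primitive sublattice of $K$ of rank $s$. By (G2), it has a basis $k_1,\ldots,k_s$ with
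\[
Q(k_i)\le r^2\mu_s(K')\le\nu.
\]

Next we study $K''$ at a prime $p$. For an integral matrix $G$, let $\rho(G)$ be the number of its elementary divisors that are not divisible by $p^{\alpha_p+1}$. This is the minimal number of generators of the column span of $G$ modulo $p^{\alpha_p+1}$, and likewise of the row span. Hence deleting a row or a column lowers $\rho(G)$ by at most one.

A Gram matrix of $K$ has at most $\ord_p(\det K)/(\alpha_p+1)<r/4$ elementary divisors divisible by $p^{\alpha_p+1}$, so it has $\rho>3r/4$. Since $K''$ is primitive, a Gram matrix of $K''$ arises from one of $K$ by deleting at most $r/4$ rows and as many columns. So it has $\rho>r/4\ge5$.

The lattice $K''_p$ is an orthogonal sum of modular lattices of rank $1$ or $2$ \cite[\S91C]{OM}. By the bound on $\rho$, the summands that are $p^j$-modular with $j\le\alpha_p$ have total rank at least $5$. Adding them one at a time, we obtain a sublattice $J^{(p)}\subseteq K''_p$ such that
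\begin{equation}\label{eqn:Jp}
\operatorname{rank}J^{(p)}\in\{4,5\}\qquad\text{and}\qquad\ord_p(\det J^{(p)})\le5\alpha_p.
\end{equation}

We now construct the sublattice of bounded rank. Let $D\le\nu^5$ be the Gram determinant of $k_1,\ldots,k_5$, and put
\[
q=\prod_{p\mid2D}p^{5\alpha_p+1}\le2D\delta^5\le\nu^8.
\]
By the Chinese remainder theorem, there are $z_1,\ldots,z_5\in K''$ such that, for each $p\mid 2D$, the first four or five of them are congruent modulo $p^{5\alpha_p+1}K''_p$ to a basis of $J^{(p)}$. We may take their coordinates with respect to $k_1,\ldots,k_s$ in $[0,q)$. Then $Q(z_i)\le(rq)^2\nu\le\nu^{18}$.

Let $J\subseteq K''$ be generated by $k_1,\ldots,k_5,z_1,\ldots,z_5$. Its rank is between $5$ and $10$, and $\det J\le\nu^{180}$. For every prime $p$, the lattice $J_p$ contains a sublattice of rank $4$ or $5$ whose determinant divides $\delta^5$ in $\z_p$. For $p\nmid2D$ we may take the span of $k_1,\ldots,k_5$. For $p\mid2D$ we take the span of the first four or five $z_i$, whose Gram determinant has the same valuation as $\det J^{(p)}$ by \eqref{eqn:Jp}. As $32\delta^5$ divides $c$, Lemma \ref{lem:local} shows that $c$ is locally represented by $J$.

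Finally, $181a\cdot192n/r<1/2$ by the choice of $C_0$. Therefore
\[
(2\det J)^a\le\nu^{181a}\le(r\mu)^{1810a}A^{1/2}\le(r\mu)^{1811a}c^{1/2}\le c.
\]
By Lemma \ref{lem:Watson}, the lattice $J\subseteq K'$ contains a vector of norm $c$. This proves the claim, and with it Lemma \ref{lem:frame}.
\end{proof}

\section{Lower bounds}\label{sec:lower}

In this section we show that each of the three quantities in Theorem \ref{mainthm} is needed. The third example below uses the argument by which Conway and Sloane \cite{CS} produce lattices that are not $s$-integrable.

\begin{thm}\label{thm:lower}
Let $n\ge1$ and $N\ge8n$.
\begin{enumerate}
\item Let $h\ge3$ be odd and $M=I_{N-1}(2)\perp I_1(h)$. Then $\mu_{N-1}(M)=2$, $H(M)=h$, and $c(M,n)\ge h-2$.
\item Let $h\ge2$ and $M=I_{4n}(h)\perp I_{N-4n}(h+1)$. Then $\mu_N(M)=H(M)=h+1$, and $c(M,n)\ge h^2-h-1$.
\item We have $c(I_N,n)\ge(1+o(1))\bigl(\frac n{2\pi e}\bigr)^2$ as $n\to\infty$, uniformly in $N$.
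\end{enumerate}
\end{thm}

\begin{proof}
The values of $\mu_i(M)$ and $H(M)$ are clear. We use repeatedly that every element of $\z_p$ is a sum of four squares in $\z_p$.

\medskip
\noindent{\bf (Case 1)} Take $L=I_1(h-2)\perp I_{n-1}(2h)$, which has minimum $h-2$. Writing $h-2=h\cdot1^2+2\cdot(-1)$, we see that $L_p$ is represented by $(I_1(h)\perp I_{4n}(2))_p$ for every $p$. On the other hand, every odd integer represented by $M$ is at least $h$.

\medskip
\noindent{\bf (Case 2)} Take $L=I_n(h^2-h-1)$. For every $p$, one of $h$ and $h+1$ is a unit in $\z_p$, and the corresponding summand of $M_p$ represents $L_p$. However, $h^2-h-1$ is not a combination of $h$ and $h+1$ with non-negative integer coefficients. So $M$ does not represent $L$.

\medskip
\noindent{\bf (Case 3)} By the Conway--Thompson theorem \cite[Chapter II, Theorem 9.5]{MH}, there is a unimodular lattice $\Lambda$ of rank $n$ with minimum $k\ge(1+o(1))n/(2\pi e)$. For large $n$, take $L=\Lambda(k-1)$, which has minimum $k(k-1)$. Each $L_p$ is an orthogonal sum of lattices of rank at most $2$, and these are represented by $(I_5)_p$. So $L$ is locally represented by $I_N$.

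Suppose that $I_N$ represents $L$. Then there are $u_1,\ldots,u_N\in\Lambda^\#=\Lambda$, not all zero, with
\[
(k-1)Q(v)=\sum_jB(v,u_j)^2\qquad(v\in\Lambda).
\]
Taking $v=u_j\ne0$ gives $Q(u_j)\le k-1$, which contradicts $\min\Lambda=k$.
\end{proof}

\end{document}
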